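\documentclass{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notations}[theorem]{Notations}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\WH}{\widetilde{\mathcal H}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\YY}{{\mathcal Y}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\id}{{\rm id}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\med}{{\rm med}}
\DeclareMathOperator*{\hocolim}{hocolim}
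\newcommand{\bd}{{\sc Proof}.\ }

\begin{document}
\title[Cohomology of the space of actions]
{The cohomology of the space of surface group actions on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rational \v Cech cohomology of the space of semiconjugacy classes of actions of the genus $g$ surface group on $S^1$, for every nonzero Euler number $e$. It has one summand for each $k\geq1$ with $d_k=2g-2-k|e|\geq0$, namely the cohomology of a $k^{2g}$-fold cover of the $d_k$-th symmetric product of the surface, shifted in degree by $(k-1)d_k$. We also show that the space of actions with Euler number $e$ has finitely generated integral cohomology.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq2$, with fundamental group $\Pi_g$. Write $S^1=\R/\Z$, $T^t(x)=x+t$ and $T=T^1$.

\begin{notations}
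Let $\HH={\rm Homeo}_+(S^1)$, and let $\WH$ be the group of homeomorphisms of $\R$ commuting with $T$. Both carry the uniform topology. Inequalities between maps, weak or strict, are meant at every point. The set $\WH$ is convex and closed under the pointwise maximum $\vee$, minimum $\wedge$ and median $\med$. For $\varphi=(a_1,b_1,\ldots,a_g,b_g)\in\HH^{2g}$, put
$$\mu(\varphi)=[\widetilde a_1,\widetilde b_1]\cdots[\widetilde a_g,\widetilde b_g]\in\WH,$$
which does not depend on the lifts.
\end{notations}

\begin{definition}
For $e\in\Z$, define subsets of $\HH^{2g}$ by
$$\RR_e=\{\mu=T^e\},\qquad\YY_e=\{\mu\geq T^e\},\qquad\PP_e=\{\mu>T^e\}.$$
Thus $\RR_e$ is the space of homomorphisms $\Pi_g\to\HH$ of Euler number $e$. Its quotient by semiconjugacy is the {\em character space} $\XX_e$.
\end{definition}

By the Milnor--Wood inequality \cite{Mi,Wo}, $\RR_e$ is nonempty exactly when $|e|\leq2g-2$. Matsumoto \cite{M1} showed that $\XX_{2g-2}$ is a point. The following extension is due to Mann \cite{Ma1}, and a second proof was given by Matsumoto \cite{M2}.

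\begin{theorem}\label{mann}
If $ke=2g-2$ with $k\geq2$, the $k$-fold lifts of a Fuchsian action give $k^{2g}$ isolated points of $\XX_e$, and $\RR_e$ has at least $k^{2g}+1$ components.
\end{theorem}

Mann and Wolff \cite{MW} proved that all isolated points come from Fuchsian actions and their lifts. The problem behind these works is to find the topology of $\RR_e$ and $\XX_e$; see \cite{Ma2}, \cite{MW}. For ${\rm PSL}(2,\R)$ it was solved by Goldman \cite{Go}, who found the components, and by Hitchin \cite{Hi}.

\begin{theorem}\label{hitchin}
For $0<|e|\leq 2g-2$, the conjugacy classes of homomorphisms $\Pi_g\to{\rm PSL}(2,\R)$ of Euler number $e$ form a vector bundle over the symmetric product $\Sym^{2g-2-|e|}\Sigma$.
\end{theorem}

The purpose of this paper is to prove the counterpart for $\HH$, at the level of cohomology.

\begin{definition}
Fix $e\neq0$ and put $d_k=2g-2-k|e|$. If $d_k>0$, let $C_k$ be the $k^{2g}$-fold cover of $\Sym^{d_k}\Sigma$ defined by the surjection $\pi_1(\Sym^{d_k}\Sigma)\to H_1(\Sigma;\Z/k)$. Let $C_k$ consist of $k^{2g}$ points if $d_k=0$, and be empty if $d_k<0$.
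\end{definition}

By \cite{Go} and \cite{Hi}, $C_k$ has the homotopy type of the character variety, in Euler number $e$, of the $k$-fold cover of ${\rm PSL}(2,\R)$. Cohomology of $\RR_e$, $\YY_e$ and $\XX_e$ always means \v Cech cohomology. The rotation group acts by conjugation, and $H^*_{S^1}$ denotes equivariant cohomology. Our main result is the following.

\begin{theorem}\label{main}
Let $e\neq0$. Then $H^*(\RR_e;\Z)$ is a finitely generated abelian group, and
$$H^q(\XX_e;\Q)\cong H^q_{S^1}(\RR_e;\Q)\cong\bigoplus_{k\geq1}H^{q-(k-1)d_k}(C_k;\Q).$$
\end{theorem}

\begin{corollary}\label{poincare}
The Poincar\'e polynomial of $\XX_e$, $e\neq0$, is
$$\sum_{k\geq1,\ d_k\geq0}t^{(k-1)d_k}\Bigl(\ \sum_{\substack{i,j\geq0\\ i+j\leq d_k}}\binom{2g}{j}t^{j+2i}+(k^{2g}-1)\binom{2g-2}{d_k}t^{d_k}\Bigr).$$
\end{corollary}

For example, for $g=3$ and $e=1$ it is
$$4097+6t+18t^2+2950t^3+411t^4+12t^5+2t^6.$$
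So $\XX_e$ behaves as if it had a perfect Morse--Bott function with critical manifolds $C_k$ of index $(k-1)d_k$. The first is the space of Theorem \ref{hitchin}. For $k\geq2$ the index vanishes exactly in the situation of Theorem \ref{mann}, and the constant term shows that the bound there is attained. For $|e|\geq g$ the Betti numbers are those of Hitchin, whereas $\XX_1$ has cohomology in degree $g(g-1)$.

The theorem is the combination of the next three statements. Conjugating by a reflection, we assume from now on that $e\geq1$.

\begin{theorem}\label{A}
The inclusions $\RR_e\subset\YY_e\supset\PP_e$ induce isomorphisms in integral cohomology.
\end{theorem}

\begin{theorem}\label{B}
The group $H_*(\PP_e;\Z)$ is finitely generated, and
$$H^q_{S^1}(\PP_e;\Q)\cong\textstyle\bigoplus_kH^{q-(k-1)d_k}(C_k;\Q).$$
\end{theorem}

Let $\Omega\subset\HH^{2g}$ be the set of tuples with no invariant probability measure. Outside $\Omega$ the translation number of $\mu$ vanishes, so that $\mu<T$. Hence
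\begin{equation}\label{omega}
\mu(\varphi)(x)\geq x+e\mbox{ for some }x\ \Longrightarrow\ \varphi\in\Omega.
\end{equation}
The following is essentially known, and a proof is included in Appendix A.

\begin{proposition}\label{harm}
There are a compact $S^1$-invariant set $\DD\subset\HH^{2g}$, a retraction $r:\Omega\to\DD\cap\Omega$, and continuous nondecreasing maps $\eta_\varphi:\R\to\R$, commuting with $T$ and continuous in $\varphi\in\Omega$, which semiconjugate $\varphi$ to $r(\varphi)$. The map $r$ is $S^1$-equivariantly homotopic to the identity, by a homotopy preserving $\RR_e$ and $\YY_e$. Moreover $H^*(\XX_e;\Q)\cong H^*_{S^1}(\RR_e;\Q)$.
\end{proposition}

The inclusions of Theorem \ref{A} are equivariant, so they induce isomorphisms in $H^*_{S^1}$ too, and Theorem \ref{main} follows. We use (\ref{omega}) in an essential way, and the case $e=0$ is not treated. Nor do we claim that these inclusions are homotopy equivalences.

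No contact geometry is used, but it suggested several steps. The space $\PP_e$ is a holonomy version of the space of contact structures transverse to the fibres of a circle bundle. Eliashberg and Thurston \cite{ET} passed from foliations to contact structures, and Bowden \cite{Bo} used this to separate components of smooth actions. Massoni \cite{Mas} found a way back, by constructing a foliation between a positive and a negative contact structure (see also \cite{MZ}). Proposition \ref{transfer} is a finite, homological analogue of his construction. The rank in Section 6 is modelled on Giroux's twisting number \cite{Gi}. Monotone step maps were used as extremal homeomorphisms by Calegari and Walker \cite{CW}.

After an outline in Section 2, we prove Theorem \ref{A} in Sections 3--5, using the finite generation from Theorem \ref{B}. The latter is proved independently in Sections 6--8.

\begin{notations}\label{tools}
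An {\em equivalence} is a weak homotopy equivalence, and {\em contractible} means weakly contractible. A cube of spaces, indexed by the subsets of a finite set, is {\em exact} if its iterated mapping cone is acyclic. The intersections of the members of a finite open cover form an exact cube. We use two standard facts.

$\bullet$ (McCord \cite{Mc}.) Give a poset the topology whose open sets are the upper sets. A continuous map to it is an equivalence if the preimage of each set $\{p'\mid p'\geq p\}$ is contractible.

$\bullet$ (Covering lemma, \cite[Theorem A.3.1]{Lu}.) Let $c\mapsto O_c$ be a monotone family of open subsets of $Y$, indexed by a poset. If $\{c\mid y\in O_c\}$ is contractible for every $y\in Y$, then $\hocolim_cO_c\to Y$ is an equivalence.
\end{notations}

\section{Outline}

The equation $\mu=T^e$ is hard to solve in families, so we first impose it at $N$ points only. Then all that matters is a finite amount of order data, called a pattern. A fixed point argument produces a solution between a subsolution and a supersolution, and shows that equality and inequality at the $N$ points give the same homology. We cannot simply let the points become dense, since the solutions may degenerate. Instead we let the points move in a simplex, and use its fundamental class to select configurations which are evenly spread {\em after} the action has been moved to the compact set $\DD$. This gives Theorem \ref{A}.

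A point of $\PP_e$ can be viewed as a connection over $\Sigma$ with nonnegative curvature. A mark of rank $k$ records that the holonomy around some point exceeds a rotation by $1/k$. We filter $\PP_e$ by the rank of the marks. Join marks of rank $k$ by a graph $\Gamma$ which fills $\Sigma$. Along each arc we can compare two sets of $k$ points on the circle. If they fail to alternate for some arc, there is room for a mark of lower rank, and nothing new is contributed. If they always alternate, each face $W$ receives an integer $m_W\geq0$, and Euler's formula gives $\sum m_W=d_k$. This is how $\Sym^{d_k}\Sigma$ appears. The ways of placing marks of lower rank in $W$ then form a sphere of dimension $(k-1)m_W-1$, which accounts for the index.

\section{Finitely many constraints}

Let $X\subset\R$ be a nonempty $T$-invariant set with $X/\Z$ finite, and let $*$ be one of $=,\geq,>,\leq,<$. Put
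$$F^*(X)=\{\varphi\in\HH^{2g}\mid\mu(\varphi)(x)*x+e,\ \forall x\in X\}.$$
For $N\geq2$, let $\Delta$ be the space of nondecreasing sequences $x=(x_i)_{i\in\Z}$ with $x_{i+N}=x_i+1$. It is the product of $\R$ and an $(N-1)$-simplex. Its faces are
$$\Delta_J=\{x\mid x_i=x_{i+1},\ \forall i\notin J\},\qquad J\subset\Z/N,$$
with $\Delta_\emptyset=\emptyset$. Let $E^*=\{(\varphi,x)\mid\varphi\in F^*(\{x_i\})\}$, and let $E^*_J$ and $\partial E^*$ be its parts over $\Delta_J$ and $\partial\Delta$.

Write the word $\mu$ as $w_n\cdots w_1$, $n=4g$, and put $u_j=w_j\cdots w_1$, $u_0=\id$. Let $j^*$ be the position of the letter inverse to $w_j$. The arrows $j-1\to j^*$ arrange $0,\ldots,n$ in a single chain
\begin{equation}\label{chain}
0\to3\to2\to1\to4\to7\to6\to5\to8\to\cdots\to n.
\end{equation}

\begin{lemma}\label{germ}
Let $\varphi_0\in\Omega$, and let $Z\subset S^1$ be finite. There are a neighbourhood $O$ of $Z$ and a continuous map $(\varphi,f)\mapsto\varphi[f]\in\HH^{2g}$, defined for $\varphi$ near $\varphi_0$ and $f\in\WH$ near $\mu(\varphi_0)$, such that $\varphi[\mu(\varphi)]=\varphi$ and $\mu(\varphi[f])=f$ over $O$.
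\end{lemma}

\bd Evaluate the $u_j$ at $\varphi_0$. Suppose a nonempty $Z'\subset Z$ satisfies $u_{j-1}Z'\subset u_{j^*}Z'$ for all $j$. By (\ref{chain}) all the $u_jZ'$ coincide, so $Z'$ is invariant, which is impossible. Hence we can number $Z=\{z_1,\ldots,z_q\}$ so that for each $i$ there is $j$ with $u_{j-1}(z_i)\notin u_{j^*}\{z_1,\ldots,z_i\}$. Choose $\beta\geq\id$ which moves $u_{j-1}(z_i)$ and is supported in a small interval about it. Given $(\varphi,f)$, replace the letter $w_j$ by $w_j\kappa$, where
$$\kappa=\med(\beta^{-1},\ \beta,\ u_{j-1}\mu^{-1}fu_{j-1}^{-1})$$
is computed from the current tuple. This makes $\mu=f$ near $z_i$, and does not alter $\mu$ near $z_1,\ldots,z_{i-1}$. Do it for $i=1,\ldots,q$ in turn. \qed

\begin{lemma}\label{faces}
(1) $F^>(X)\subset F^\geq(X)$ and $F^<(X)\subset F^\leq(X)$ are equivalences.

(2) If $x$ is an interior point of $\Delta_J$, then $F^*(\{x_i\})\times\{x\}\subset E^*_J$ is an equivalence for $*\in\{=,\geq,>\}$.
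\end{lemma}

\bd Take a compact family in $E^\geq_J$. By (\ref{omega}), the parameter space has a finite open cover such that Lemma \ref{germ} applies on each member, with the points $x_i$ staying in a compact part of $O$. Choose functions $\chi_\alpha\geq0$ supported in these members, with $\max\chi_\alpha=1$. Given a continuous rule $f_t(\mu)$ with $f_0(\mu)=\mu$, replace $\varphi$ by $\varphi[f_{t\chi_\alpha}(\mu(\varphi))]$ for each $\alpha$ in turn. For small $t$ this defines a homotopy of the family which does not move $x$.

The rule $f_t(\mu)=T^t\mu$ pushes the family into $E_J^>$ for all $t>0$. The rule $T^{-t}\mu$, applied near the parameters where some equality holds, does the same for $F^\leq$. This proves (1), and shows that $E_J^>\subset E_J^\geq$ is an equivalence.

The rule $f_t(\mu)=\med(T^{-t}\mu,T^e,T^t\mu)$ preserves $E^=_J$, and makes $\mu=T^e$ on a neighbourhood of the $x_i$ of uniform size. After that we can move $x$ slightly towards an interior point of $\Delta_J$. In $E_J^>$ we can do so at once. Thus $E^=_J$ and $E_J^>$ are equivalent to their parts over the interior of $\Delta_J$. Conjugation by piecewise linear maps shows that these parts are products. \qed

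\section{Patterns}

In this section $X=N^{-1}\Z$, $N\geq1$, and $\sigma=T^{1/N}$. We work in the $\Z^{2g}$-cover $\WH^{2g}$ of $\HH^{2g}$. Homology isomorphisms and exact cubes of invariant subsets descend to the quotient.

Let $M_N$ be the monoid of nondecreasing maps $X\to X$ commuting with $T$. Its invertible elements are the powers of $\sigma$, and a product is invertible only if all its factors are. Rounding the values of $c\in\WH$ down or up to $X$ gives $\lfloor c\rfloor,\lceil c\rceil\in M_N$.

\begin{definition}
The {\em pattern} of $c\in\WH$ is the function ${\rm sign}(c(x)-y)$ on $X\times X$. We write $p\leq p'$ if $p$ is obtained from $p'$ by changing some values to $0$. A tuple $c=(c_1,\ldots,c_n)$ is {\em matched} if $c_j$ and $c_{j^*}^{-1}$ have the same pattern for all $j$. Put $\pi(c)=c_1c_4c_3c_2\,c_5c_8c_7c_6\cdots$.
\end{definition}

By (\ref{chain}), the formula $c_j=u_{j-1}^{-1}u_{j^*}$ is a bijection between tuples $c$ and tuples $u=(u_0,\ldots,u_n)$ in $\WH$ with $u_0=\id$, and $u_n=\pi(c)$. The patterns of the $c_j$ depend only on $u|_X$. The tuple $c$ is matched if and only if there is $\varphi\in\WH^{2g}$ with $w_ju_{j-1}=u_j$ on $X$ for all $j$. Such $\varphi$ form a convex set, and linear interpolation selects one continuously.

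Let $\TT$ be the space of matched tuples for which every $u_j$ is affine between consecutive points of $X$. Any matched tuple gives a point of $\TT$ by interpolation. We have just seen that $\WH^{2g}\to\TT$ is a homotopy equivalence over every subset of $\TT$. In particular $\TT$ is contractible. Let $\TT^*=\{u_n*T^e\}\subset\TT$ be the subset corresponding to $F^*(X)$.

For $f\in M_N$, put
$$S^-(f)=\{\varphi\mid\mu<f\mbox{ on }X\},\qquad S^+(f)=\{\varphi\mid\mu>f\mbox{ on }X\}.$$
If $p$ is the pattern of a matched tuple $c$, put $\underline p=\pi(\lfloor c_1\rfloor,\ldots,\lfloor c_n\rfloor)\in M_N$.

\begin{lemma}\label{poset}
The pattern map is an equivalence from $S^-(f)$ to the open set $\{p\mid\underline p<f\}$ of matched patterns.
\end{lemma}

\bd We have $\pi(c)\geq\underline p$ on $X$. Conversely the $c_j$ can be chosen independently, with their given patterns, so as to be close to $\lfloor c_j\rfloor$ at the points of $X$ and slightly to their right. Choosing them from the leftmost factor to the rightmost, we make $\pi(c)$ as close to $\underline p$ on $X$ as we wish. So the image is as stated. A pattern consists of the signs of linear functions of $u$. Hence in $\TT$ the preimage of $\{p'\geq p\}$ is star-shaped about any of its points of pattern $p$. Apply McCord's theorem. \qed

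\begin{lemma}\label{trace}
Let $f\in M_N$ and $X'=f(X)$. The inclusion $S^\pm(f)\subset S^\pm(f|_{X'})$, where only the inequalities on $X'$ are retained, is an equivalence.
\end{lemma}

\bd By symmetry consider $S^-$. For $x\in X$ let $x^-$ be the largest point of $X'$ with $x^-\leq x$. Choose an isotopy $\kappa_t$, $0\leq t<\infty$, from the identity, which fixes $X'$ and moves each $x$ monotonically towards $x^-$, with limit $x^-$. The inequality at $x$ for $\kappa_t^{-1}\varphi\kappa_t$ reads $\mu(\kappa_tx)<f(x)$. So the conjugation preserves both sets. Since $\mu(x^-)<f(x^-)\leq f(x)$, it eventually carries any compact subset of the larger set into the smaller. \qed

\medskip
For $m\in\Z$ and $I\subset X/\Z$, let $f_{m,I}\in M_N$ equal $\sigma^{m+1}$ on $I$ and $\sigma^m$ elsewhere.

\begin{lemma}\label{cube}
The cube $I\mapsto S^-(f_{m,I})$ is exact if $m\geq1$. The cube $I\mapsto S^+(f_{m,I})$ is exact if $m\geq2g$.
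\end{lemma}

\bd Suppose $\underline p=\sigma^m$. Then every $\lfloor c_j\rfloor$ is a power $\sigma^{m_j}$, and matching gives $m_j+m_{j^*}\in\{-1,0\}$. Hence $-2g\leq m\leq0$. For any other $m$, a pattern with $\underline p<\sigma^{m+1}$ has $\underline p(x)<\sigma^mx$ for some $x$. So the sets of Lemma \ref{poset} form the cube of intersections of an open cover. This proves the first statement. The second follows from the case $m<-2g$ by reflection. \qed

\begin{proposition}\label{acyclic}
If $f\in M_N$ has positive translation number, then $S^-(f)$ has the homology of a point. Consequently so does $\TT^\leq$.
\end{proposition}

\bd Use induction on $N$. If $f$ is not invertible, Lemma \ref{trace} and a conjugation reduce $N$. For $f=\sigma^m$, $m\geq1$, use descending induction on $m$. Since $\mu<T^{2g}$ always, $S^-(\sigma^m)=\WH^{2g}$ for large $m$. In the exact cube of Lemma \ref{cube}, each $f_{m,I}$ with $I\neq\emptyset$ has positive translation number, and is either $\sigma^{m+1}$ or not invertible. So all vertices but $S^-(\sigma^m)$ have the homology of a point, and then this one does too. For the last statement take $f=T^e$ and use Lemma \ref{faces}. \qed

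\medskip
We recall Dold's fixed point transfer \cite{Do}. Let $B$ be a compact polyhedron, $K$ a compact convex set of finite dimension, and $\Phi\subset B\times K$ the fixed point set of a continuous family of self-maps of $K$. There is a map $H^*(\Phi)\to H^*(B)$ in \v Cech cohomology, natural in $B$, which is left inverse to the map induced by the projection.

\begin{proposition}\label{transfer}
The inclusion $i:\TT^=\to\TT^\geq$ is a homology isomorphism.
\end{proposition}

\bd We construct a fixed point problem with parameter $(c^+,c^-)\in\TT^\geq\times\TT$. Two preparations are needed.

First, if $l_j\leq r_j$ and $\pi(l)\leq h\leq\pi(r)$ in $\WH$, there is a continuous choice of $c$ with $l_j\leq c_j\leq r_j$ and $\pi(c)=h$. For two factors take $c_1=hl_2^{-1}\wedge r_1$ and $c_2=c_1^{-1}h=l_2\vee r_1^{-1}h$, and then use induction.

Secondly, choose $b_p\in\WH$ for each pattern $p$, having that pattern. For $b\in\WH$ let $\omega_p(b)$ be the positive part of the minimum of $p(x,y)(b(x)-y)$ over the pairs with $p(x,y)\neq0$. It is positive exactly when $p$ is below or equal to the pattern of $b$. Hence $\rho(b)=\sum\omega_p(b)b_p/\sum\omega_p(b)$ is continuous and has the same pattern as $b$. It sends a set of bounded displacement into the convex hull of finitely many $b_p$.

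The unknown is a tuple $b$ with $b_{j^*}=b_j^{-1}$, recorded by one index $j$ from each pair. Put
$$\hat b_j=\med(c_j^+,c_j^-,b_j),\qquad l_j=c_j^-\wedge\hat b_j,\qquad r_j=c_j^+\vee\hat b_j$$
for all $j$. Since $\pi(r)\geq\pi(c^+)\geq T^e$, we obtain $c$ between $l$ and $r$ with $\pi(c)=\pi(l)\vee T^e$. Our map sends $b$ to $b'$, where for the recorded indices
$$b'_j=\rho\bigl((c_j\wedge c_j^+)\vee(c_{j^*}^{-1}\wedge c_j^-)\bigr).$$
Over a compact set of parameters it takes values in a compact convex set of finite dimension.

Let $b$ be a fixed point. At a given $(x,y)$, let $s^\pm,s,\gamma,\gamma'$ be the values of the patterns of $c_j^\pm,b_j,c_j,c_{j^*}^{-1}$, and put $\hat s=\med(s^+,s^-,s)$. As $c^\pm$ are matched and inversion reverses the order,
$$s^-\wedge\hat s\leq\gamma\leq s^+\vee\hat s,\qquad s^+\wedge\hat s\leq\gamma'\leq s^-\vee\hat s,\qquad s=(\gamma\wedge s^+)\vee(\gamma'\wedge s^-).$$
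If $s^+\geq s^-$, then $\gamma'=\hat s$ and $s^-\leq\gamma\leq s^+$, whence $s=\gamma=\hat s$. If $s^+\leq s^-$, likewise $\gamma=\hat s=s=\gamma'$. Thus $c$ is matched, and its signs lie between those of $c^+$ and $c^-$.

So a fixed point determines a point of $\TT^\geq$. It lies in $\TT^=$ if $c^-\in\TT^\leq$, because $\pi(l)\leq\pi(c^-)$. If $c^+=c^-$, it has the same pattern as $c^+$, and is joined to $c^+$ by a segment in the coordinates $u$.

Take coefficients in any field. Applying the transfer over all compact polyhedra mapping to the parameter space, we obtain
$$t:H^*(\TT^\geq)\to H^*(\TT^\geq\times\TT),\qquad t':H^*(\TT^=)\to H^*(\TT^\geq\times\TT^\leq).$$
Here $t'i^*$ is the restriction of $t$. Each of $t,t'$ becomes the identity on restricting to the diagonal $c^+=c^-$. In particular $t'$ is injective. As $\TT$ is contractible, $t$ is induced by the first projection. By Proposition \ref{acyclic}, $t'i^*$ is therefore an isomorphism. Hence so are $t'$ and $i^*$. \qed

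\section{From finite sets to the circle}

Let $X=N^{-1}\Z$ and $S_N=\{\varphi\in\HH^{2g}\mid\mu>T^{e+1/N}\mbox{ on }X\}$. Then $S_N\subset\PP_e$, and any compact subset of $\PP_e$ lies in $S_N$ for all large $N$.

Recording $x$ and the points $u_j(x_i)$ maps $E^*$ onto the quotient by $\Z^{2g}$ of a union of cells of a locally finite hyperplane arrangement. As in Section 4, this is a homotopy equivalence over $\Delta$. So singular and \v Cech cohomology agree for $(E^*,\partial E^*)$, and are computed by the iterated mapping cone of the cube $J\mapsto E^*_J$.

\begin{lemma}\label{total}
For $N\geq2g$, the inclusions of $(E^=,\partial E^=)$ and of $S_N\times(\Delta,\partial\Delta)$ in $(E^\geq,\partial E^\geq)$ are homology isomorphisms.
\end{lemma}

\bd The first claim follows from Lemma \ref{faces} and Proposition \ref{transfer}, applied to each face. For the second we may replace $E^\geq$ by $E^>$. Put $y_i=i/N$. Let $S^J$ be the set of $\varphi$ with $\mu(y_i)>y_i+e$ for $i\in J$, and $\mu(y_i)>y_{i+1}+e$ for $i\notin J$. Then $S^\emptyset=S_N$, and the cube $J\mapsto S^J$ is exact by Lemma \ref{cube}. Let
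$$A_J=\{(\varphi,x)\in S^J\times\Delta_J\mid\mu>T^e\mbox{ on the closed interval between $x_i$ and }y_i,\ \forall i\}.$$
These sets increase with $J$, and $S_N\times\Delta_J\subset A_J\subset E^>_J$.

Let $J\neq\emptyset$, and let $x^J_i$ be the first $y_j$ with $j\geq i$, $j\in J$. Then $x^J$ is interior to $\Delta_J$. The projection $A_J\to S^J$ has convex fibres and the section $\varphi\mapsto(\varphi,x^J)$, so it is an equivalence. The composite of this section with $A_J\subset E^>_J$ is $S^J\subset F^>(\{x_i^J\})\to E^>_J$. It is an equivalence by repeated use of Lemma \ref{trace}, and by Lemma \ref{faces}. So the cube of pairs $(E^>_J,S_N\times\Delta_J)$ has the same relative chains, up to quasi-isomorphism, as the cube of pairs $(S^J,S_N)$. The latter has acyclic iterated cone. \qed

\medskip
Let $\omega$ generate $H^{N-1}(\Delta,\partial\Delta)$. Notice that $\YY_e\times\Delta\subset E^\geq$ and $\RR_e\times\Delta\subset E^=$.

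\begin{lemma}\label{kkm}
Let $(A,B)$ be $(\RR_e,E^=)$ or $(\emptyset,\emptyset)$, and let $\alpha\in H^q(\YY_e,A)$. For large $N$, the class $\alpha\times\omega$ is the restriction of a class in $H^{q+N-1}(E^\geq,B\cup\partial E^\geq)$.
\end{lemma}

\bd By Proposition \ref{harm}, $\alpha=r^*\alpha_0$ for a class $\alpha_0$ on the compact pair $(\YY_e\cap\DD,A\cap\DD)$. Put $\YY'=\DD\cap\{\mu\geq T^{e-2/N}\}$. Put $A'=\YY'\cap\{\mu\leq T^{e+2/N}\}$ in the first case, and $A'=\emptyset$ in the second. By the continuity of \v Cech cohomology, $\alpha_0$ extends to a class $\alpha'$ on $(\YY',A')$ for large $N$.

Let $\Delta'\subset\Delta$ be defined by $1/(2N)\leq x_{i+1}-x_i\leq2/N$, and let $\omega'$ be the generator for $(\Delta',\partial\Delta')$ corresponding to $\omega$. By (\ref{omega}) we can define
$$\Psi:E^\geq\to\DD\times\Delta,\qquad\Psi(\varphi,x)=(r(\varphi),(\eta_\varphi(x_i))_i).$$
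It preserves $E^\geq$, $E^=$ and the part over $\partial\Delta$. Therefore it maps $E'=\Psi^{-1}(\DD\times\Delta')$ into $\YY'\times\Delta'$, and $E'\cap B$ into $A'\times\Delta'$. Pull $\alpha'\times\omega'$ back to $E'$. By excision we get a class on $E^\geq$ relative to the union of $B$ and $\Psi^{-1}(\DD\times(\Delta\setminus{\rm Int}\,\Delta'))$. The last set contains $\partial E^\geq$. On $\YY_e\times\Delta$, a straight homotopy in the second coordinate joins $\Psi$ to $r\times\id$ and preserves $\partial\Delta$. So our class restricts to $\alpha\times\omega$. \qed

\medskip
{\sc Proof of Theorem \ref{A}.} The product with $\omega$ is an isomorphism. By Lemma \ref{total}, $H^*(E^\geq,E^=\cup\partial E^\geq)=0$. So Lemma \ref{kkm} gives $H^*(\YY_e,\RR_e)=0$.

Next, by Lemma \ref{total} the composite
$$H^{q+N-1}(E^\geq,\partial E^\geq)\to H^q(\YY_e)\to H^q(\PP_e)\to H^q(S_N)$$
is an isomorphism. Any class on $\YY_e$ is in the image of the first map for large $N$. Hence the second map is injective. The same lemma shows that $H_*(S_N)\to H_*(\PP_e)$ is injective. It is onto for large $N$, since $H_*(\PP_e)$ is finitely generated by Theorem \ref{B}. So the third map is then an isomorphism, and the second is onto. \qed

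\section{Marks}

We turn to Theorem \ref{B}. Fix $o\in\Sigma$ and a countable group $\MM$ of diffeomorphisms, equal to the identity near $o$, which maps onto the mapping class group. Fix a countable dense $\MM$-invariant set $Q\subset\Sigma\setminus\{o\}$. For finite $A\subset Q$, let $\Sigma_A$ be obtained by replacing each $s\in A\cup\{o\}$ by its circle $\partial_s$ of tangent directions. Take the base point on $\partial_o$.

A homomorphism $\pi_1(\Sigma_A)\to\WH$ is a flat bundle with fibre $\R$, on which $T$ acts, trivialized over the base point. Let $h_s$ be its counterclockwise holonomy around $s$. We call it a {\em connection} if $h_s\geq\id$ for $s\in A$, and $h_o>T^e$. Let $P$ be the union over $A$ of the spaces of connections, modulo twisting by ${\rm Hom}(\Pi_g,\langle T\rangle)$. Here and below, a compact family is understood to lie in some finite stage $A$.

The holonomies along standard generators missing $Q$ define an $S^1$-equivariant map $P\to\PP_e$, since $\mu$ is an ordered product of the $h_s$. It is an equivalence: contract the $h_s$, $s\in A$, linearly to the identity and solve for $h_o$.

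\begin{definition}
A {\em mark of rank $k$} at $s\in A$ is a continuous family of $T$-invariant subsets $F_\theta$ of the fibres over $\theta\in\partial_s$, with $k$ points per period, such that as $\theta$ turns counterclockwise,

(1) each point moves strictly downwards relative to parallel transport;

(2) after a full turn each point arrives at its successor.
\end{definition}

Thus $h_s$ sends each point of $F_\theta$ strictly above its successor. Conversely, suppose that $F_\theta$ is prescribed at finitely many directions, subject to the inequalities implied by (1) and (2). Then the extensions to a mark form a convex set, and linear interpolation selects one. So a mark may always be replaced by finitely many of its sets $F_\theta$.

\begin{definition}
Let $Z^k$ be the homotopy colimit, over the nonempty finite sets $S\subset Q$, of the spaces of connections in $P$ with a mark of rank $\leq k$ at each point of $S$. The maps forget marks. Put $Z^0=\emptyset$ and $Z^\infty=\bigcup Z^k$.
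\end{definition}

The groups $S^1$ and $\MM$ act on each $Z^k$.

\begin{lemma}\label{exhaust}
The projection $Z^\infty\to P$ is a homology isomorphism.
\end{lemma}

\bd A relative cycle involves only a finite set $A$, and on it $h_o>T^{e+\delta}$ for some $\delta>0$. Take $s\in Q\setminus A$ near $o$, and deform the connections by putting $h_s=T^t$ and replacing $h_o$ by $T^{-t}h_o$, $0\leq t\leq\delta$. The existing marks are unaffected. At the end all these connections admit one and the same mark at $s$, of rank greater than $1/\delta$. Adding it cones off the cycle, fibre by fibre over $P$. \qed

\medskip
Fix $k$. For disjoint finite $S,S'\subset Q$, let $P(S,S')$ be the space of connections with marks of rank $k$ on $S$ and of rank $<k$ on $S'$. Then $Z^k$ is the union of the homotopy colimits over $\{S\neq\emptyset\}$ and over $\{S'\neq\emptyset\}$. Forgetting $S'$ retracts the first to the part $S'=\emptyset$. Forgetting $S$ retracts the second to $Z^{k-1}$. So the relative homology of $(Z^k,Z^{k-1})$ is that of the map
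\begin{equation}\label{UV}
\hocolim_{S,S'\neq\emptyset}P(S,S')\to\hocolim_{S\neq\emptyset}P(S,\emptyset).
\end{equation}

\begin{definition}
A {\em graph} $\Gamma$ is a finite set of smooth arcs with ends in $Q$ and otherwise missing $Q\cup\{o\}$. The arcs must be embedded and disjoint after the set $V(\Gamma)$ of their ends is blown up. The complementary regions in $\Sigma$, called {\em faces}, must be open discs. Loops and parallel arcs are allowed. An arc between marks is {\em tied} if transport along it takes some point of the set $F_\theta$ at one end to the set $F_{\theta'}$ at the other.
\end{definition}

By condition (1), a generic small turn of its initial direction makes an arc untied. The next lemma is proved in Appendix B.

\begin{lemma}\label{arcs}
Let $S\subset Q$ be finite and nonempty, and let $\mathcal A$ be a $C^1$-dense set of arcs as above with ends in $S$. The graphs made of arcs of $\mathcal A$ form a contractible poset under inclusion.
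\end{lemma}

Let $P_\Gamma(S')\subset P(V(\Gamma),S')$ be the open set where no arc of $\Gamma$ is tied. Put $P_\Gamma=P_\Gamma(\emptyset)$ and $U_\Gamma=\hocolim_{S'\neq\emptyset}P_\Gamma(S')$.

\begin{lemma}\label{graphs}
The relative homology of $(Z^k,Z^{k-1})$, ordinary or equivariant, is that of $\hocolim_\Gamma U_\Gamma\to\hocolim_\Gamma P_\Gamma$, compatibly with $\MM$.
\end{lemma}

\bd By Lemma \ref{arcs} and the covering lemma, $P(S,S')$ is the homotopy colimit, over graphs with $V(\Gamma)\subset S$, of its open subsets where $\Gamma$ is untied. Insert this in (\ref{UV}). For fixed $\Gamma$ and $S'$, the choice $S=V(\Gamma)$ is terminal. \qed

\section{Labelled graphs}

In this section $X=k^{-1}\Z$ and $\sigma=T^{1/k}$. Fix a graph $\Gamma$. The boundary of a face $W$, run counterclockwise, consists of arcs and of {\em corners}. The latter are parts of the circles $\partial_v$, run clockwise. Choose a base direction inside one corner of $W$. Choose also a {\em path system}: a linear order without last element on $(Q\cup\{o\})\cap W$, and paths in $W$ from the base direction to these points, such that the holonomy $h_W$ of $\partial W$ is always the product of the transported $h_s$, the earlier ones applied first. For example, identify $W$ with a convex region and use the rays from a generic point of the corner.

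A {\em numbering} of the mark at a vertex $v$ identifies each $F_\theta$ with $X$, respecting the order and $T$. It is continuous in $\theta$ except for a jump by one step at one fixed generic direction, whose position is immaterial. Choosing numberings, and a representative of the twisting class, defines a regular cover of $P_\Gamma$. On this cover the transport $a_\gamma$ along an oriented arc has a locally constant {\em label} $\lceil a_\gamma\rceil\in M_k$. For a labelling $\lambda$, let $\widehat P_\lambda$ be the corresponding part of the cover. Let $\widehat P_\lambda(S')$ and $\widehat U_\lambda$ be the pull-backs of $P_\Gamma(S')$ and $U_\Gamma$ to it.

Let $\lambda_W\in M_k$ be the composite of the labels along $\partial W$, with $\sigma^{-1}$ inserted at each jump. Put
$$f_W=\sigma^{-1}\lambda_W\ \ (o\notin W),\qquad f_W=T^{-e}\sigma^{-1}\lambda_W\ \ (o\in W).$$
Call $\lambda$ {\em invertible} if all labels are. Then $f_W=\sigma^{m_W}$. The exponents of the two labels of an arc add up to $1$. Hence
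\begin{equation}\label{count}
\textstyle\sum_Wm_W=\#{\rm arcs}-\#{\rm vertices}-\#{\rm faces}-ke=d_k.
\end{equation}

For $s\in S'\cap W$, let $F_s$ be the set given by the mark at the end of the path to $s$, transported to the base direction. Let $\beta_s(y)$ be the least point of $F_s$ strictly above $y$, so that $\beta_s<h_s$. Let $\beta_W$ be the ordered product of the $\beta_s$, and put $\ell_W=\lfloor\beta_W\rfloor\in M_k$. Then $\ell_W\geq\id$. If $S'\cap W=\emptyset$ then $\ell_W=\id$, and otherwise $\ell_W$ is not invertible. The value $\beta_W(y)$ is upper semicontinuous in $y$ and the $F_s$, and does not increase when marks are forgotten.

For a family $f=(f_W)$ in $M_k$, let $L(S';f)$ be the space of all families $(F_s)_{s\in S'}$ of nonempty $T$-invariant subsets of $\R$, each with a locally constant number $<k$ of points per period, such that $\ell_W\leq f_W$ for all $W$. Put $L(f)=\hocolim_{S'\neq\emptyset}L(S';f)$.

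We add to our data coordinates on the fibres over the base directions and the ends of the arcs, extending the numberings and compatible with $T$. These are convex choices and do not affect homotopy types.

\begin{lemma}\label{local}
The map $\widehat P_\lambda(S')\to L(S';f)$ is an equivalence. In particular $\widehat P_\lambda$ is contractible if all $f_W\geq\id$, and empty otherwise, and $\widehat U_\lambda\simeq L(f)$.
\end{lemma}

\bd The chosen directions cut the circles $\partial_v$ into pieces. The clockwise transport $c$ along a piece satisfies $c<\id$ on $X$, or $c<\sigma^{-1}$ on $X$ if the piece contains the jump. As $\partial W$ ends with a piece, $h_W<\lambda_W$ on $X$. This gives $\ell_W\leq f_W$.

Work in a stage $A$ which contains an unmarked point $s_W$ of each face. Up to contractible choices (the rest of the marks, and the trivialization at the base point), a point of $\widehat P_\lambda(S')$ consists of:

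(a) the maps $a_\gamma$, in convex sets specified by $\lambda$, and the sets $F_s$;

(b) the maps $c$, subject to the inequalities above, and the maps $h_s$, $s\neq s_W$, subject to $h_s>\beta_s$ for $s\in S'$, $h_o>T^e$, and $h_s\geq\id$ otherwise.

The only further condition is $h_{s_W}\geq\id$, that is,
\begin{equation}\label{slack}
\textstyle\prod_{s\neq s_W}h_s\leq h_W\quad\mbox{for each }W,
\end{equation}
where $h_W$ is a product of maps $a_\gamma$ and $c$. Project to the data (a). Given two points of a fibre, take the maximum of their maps $c$ and the minimum of their maps $h_s$. The result is joined to both by segments in the fibre. So it suffices to find a continuous section over the set where $\ell_W\leq f_W$.

Given $\delta>0$, choose each $c$ to be within $\delta$ of its upper bound at $x$ on the whole interval $[\sigma^{-1}x+\delta,x]$, for all $x\in X$. Take $h_o=T^{e+\delta}$, $h_s\leq T^\delta\beta_sT^\delta$ for $s\in S'$, and $h_s=\id$ otherwise. These choices can be made continuously. Since no arc is tied and $\beta_W$ is semicontinuous, for all small $\delta$ and all $y\in[\sigma^{-1}x+\delta,x+\delta]$ we have
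$$\textstyle h_W(y)\geq\lambda_W(x)-\delta>\prod h_s(x+\delta)\geq\prod h_s(y).$$
The bound on $\delta$ is locally uniform in (a). A continuous choice of $\delta$ gives the section. \qed

\begin{lemma}\label{cone}
If all $f_W\geq\id$ and some $f_W$ is not invertible, then $L(f)$ is contractible.
\end{lemma}

\bd Fix such a face $W$. A compact family involves finitely many points of $Q$, and satisfies $\beta_W<\sigma f_W-\delta$ on $X$ for some $\delta>0$. Choose $s\in Q\cap W$ later than all those points which lie in $W$, and put $F_s=\sigma f_W(X)-\delta$. This set has fewer than $k$ points per period, and $\beta_s\beta_W\leq\sigma f_W-\delta$ on $X$. So $F_s$ can be added throughout the family, and cones it off. \qed

\medskip
Let $N_m$ be the poset of noninvertible $f\in M_k$ with $\id\leq f\leq\sigma^m$. The sphere $S^{-1}$ is empty.

\begin{lemma}\label{sphere}
(1) $N_m\simeq S^{(k-1)m-1}$, and conjugation by $\sigma$ has degree $(-1)^{(k-1)m}$.

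(2) The elements of $N_{m+m'}$ comparable with $\sigma^m$ form a join $N_m*N_{m'}$, and its inclusion in $N_{m+m'}$ is an equivalence.
\end{lemma}

\bd Send $f$ to the indicator function of $\{(x,j)\mid f(x)\geq\sigma^jx\}$, where $x\in X/\Z$ and $1\leq j\leq m$. This realizes the order complex of the interval $[\id,\sigma^m]$ as a convex polytope with nonempty interior in $\R^{km}$, the order polytope \cite{St}. A point lies in the open simplex given by the chain of its level sets. Hence the simplex of invertible elements is the intersection with the subspace $D$ of functions independent of $x$. The polytope is invariant under the cyclic shift of $x$, so by averaging $D$ meets its interior. Thus $N_m$ is equivalent to the complement of $D$ in the polytope, and so to $\R^{km}\setminus D$. This gives (1).

In (2), the elements of $[\id,\sigma^{m+m'}]$ comparable with $\sigma^m$ span the part of the polytope where all coordinates with $j\leq m$ are at least as large as all those with $j>m$. It is again convex and invariant, with nonempty interior. \qed

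\medskip
Put $r_k=(k-1)d_k$. This number is even, since $d_k$ is even when $k$ is.

\begin{proposition}\label{link}
Let $\widehat P_\lambda\neq\emptyset$.

(1) If $\lambda$ is not invertible, $\widehat U_\lambda$ is contractible.

(2) If $\lambda$ is invertible, $\widehat U_\lambda\simeq S^{r_k-1}$. The simultaneous shift of all numberings has degree $1$.

(3) If $\Gamma\subset\Gamma'$, and $\lambda'$ is an invertible labelling extending $\lambda$ with $\widehat P_{\lambda'}\neq\emptyset$, then $\widehat U_{\lambda'}\to\widehat U_\lambda$ is an equivalence.
\end{proposition}

\bd Point (1) follows from Lemmas \ref{local} and \ref{cone}. For (2), let
$$\NN=\textstyle\prod_W(N_{m_W}\cup\{\id\})\setminus\{(\id,\ldots,\id)\}.$$
Its realization is the join of the $N_{m_W}$. For each $S'\neq\emptyset$, the open sets $\{\ell\leq f'\}$, $f'\in\NN$, cover $\widehat P_\lambda(S')$. The indices of those containing a given point have the least element $\ell$. By the covering lemma, $\widehat U_\lambda$ is the homotopy colimit over $\NN$ of its parts $\widehat U_\lambda(f')$ where $\ell\leq f'$. The proof of Lemma \ref{local} gives $\widehat U_\lambda(f')\simeq L(f')$, which is contractible by Lemma \ref{cone}. So $\widehat U_\lambda\simeq\NN$, and (2) follows from Lemma \ref{sphere} and (\ref{count}).

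In (3) we may assume that a single arc $\gamma$ is added. If it leads to a new vertex, use the same base direction and paths for both graphs, with one more path to that vertex for $\Gamma$. Then $\ell$ is unchanged, and the map is the identity of $\NN$.

Otherwise $\gamma$ cuts a face $W$ into $W_1$ on its left and $W_2$ on its right. Let the base direction of $W$ be the initial direction $\theta$ of $\gamma$. Take the base directions $\theta_i$ of $W_i$ next to $\theta$, with no jump between. Let $c_1$ and $c_2$ be the transports from $\theta_1$ to $\theta$ and from $\theta$ to $\theta_2$. The path system of $W_2$ followed by that of $W_1$ gives one for $W$, and
$$\beta_W=c_1\beta_{W_1}(c_2c_1)^{-1}\beta_{W_2}c_2.$$
Let $\NN'$ be the poset for $\lambda'$, and let $f'\in\NN'$ have entries $f_1,f_2$ at $W_1,W_2$. Consider the part of $\widehat U_{\lambda'}(f')$ where
$$\beta_{W_1}(c_2c_1)^{-1}\beta_{W_2}<\sigma f_1f_2\quad\mbox{on }X.$$
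This condition persists when the $c_i$ or $f'$ increase, and when marks are forgotten. It holds on the section of Lemma \ref{local} for small $\delta$, since there $(c_2c_1)^{-1}\beta_{W_2}<f_2+\delta$ on $X$. So by the same proof this part is still contractible. On it we have $\ell_W\leq f_1f_2$. Therefore $\widehat U_{\lambda'}\to\widehat U_\lambda$ is identified with the map $\NN'\to\NN$ which replaces $(f_1,f_2)$ by $f_1f_2$. This map lies below, and so is homotopic to, the monotone map which gives $f_1\sigma^{m_{W_2}}$ if $f_1\neq\id$, and $f_2$ if $f_1=\id$. The latter realizes the inclusion of Lemma \ref{sphere} (2), joined with the identity for the other faces. \qed

\section{Symmetric products}

Let $\mathcal C$ be the poset of pairs $(\Gamma,c)$, where $c$ is a component of $P_\Gamma$ with invertible labels, ordered by restriction. Let $\mathcal S$ be the poset of pairs $(\Gamma,m)$, where $m_W\geq0$ and $\sum m_W=d_k$, the numbers being added when faces merge. Both are empty if $d_k<0$.

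\begin{lemma}\label{sym}
The map $\mathcal C\to\mathcal S$ is a covering, equivalent to $C_k\to\Sym^{d_k}\Sigma$. The equivalence of the bases is compatible with $\MM$.
\end{lemma}

\bd The open sets $\prod_W\Sym^{m_W}W$ of $\Sym^{d_k}\Sigma$ are contractible. The graphs missing a given divisor form a contractible poset, as an increasing union of the posets of Lemma \ref{arcs}. The covering lemma gives $\mathcal S\simeq\Sym^{d_k}\Sigma$.

Invertible labellings with given $m$ exist by (\ref{count}), and any two differ by an integral cellular $1$-cocycle. Renumbering adds a coboundary, and twisting adds $k$ times a cocycle. So by Lemma \ref{local}, $\mathcal C\to\mathcal S$ is a principal covering with group $H^1(\Sigma;\Z/k)$. To move one point of the divisor across an arc $\gamma$, add a parallel arc $\gamma'$ with that point between them, delete $\gamma$, restore it with no point between them, and delete $\gamma'$. This changes the exponent of the label of $\gamma$ by $\pm1$, according to the direction of crossing. So moving a point around a loop has the Poincar\'e dual of that loop as its monodromy, up to sign. \qed

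\begin{proposition}\label{thom}
The group $H_*(Z^k,Z^{k-1};\Z)$ is finitely generated, and vanishes if $d_k<0$. Moreover $H^q_{S^1}(Z^k,Z^{k-1};\Q)\cong H^{q-r_k}(C_k;\Q)$, compatibly with a subgroup of finite index in $\MM$.
\end{proposition}

\bd Use the spectral sequence of the homotopy colimit of Lemma \ref{graphs}. By Proposition \ref{link} (1), only the components in $\mathcal C$ contribute. Such a component is $\widehat P_\lambda/\Z$, where $\Z$ shifts all numberings. A full turn of $S^1$ lifts to the shift by $k$ steps. By Proposition \ref{link} (2), the relative homology over the component is $\Z$ in degrees $r_k$ and $r_k+1$. Its rational equivariant homology is $\widetilde H_{r_k-1}(\widehat U_\lambda;\Q)$, placed in degree $r_k$. By (3) these groups form local systems on $\mathcal C\simeq C_k$. It remains to show that the $\MM$-invariant system $\mathcal L=\widetilde H_{r_k-1}(\widehat U_\lambda;\Z)$ is trivial.

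This is clear if $d_k=0$. If $d_k\geq2$, then $\pi_1(C_k)=kH_1(\Sigma;\Z)$, which has no nonzero ${\rm Sp}(2g,\Z)$-invariant homomorphism to $\Z/2$.

Let $d_k=1$, so that $k$ is odd. An orientation of $\widehat U_\lambda$ is determined by the base direction and the path system in the face $W$ with $m_W=1$. The numbering is irrelevant by Lemma \ref{sphere}. For the choices made in the proof of Proposition \ref{link} (3), which do not depend on the labels, the maps there preserve these orientations. The sign comparing two choices in $W$ does not depend on the labels either. Indeed, by the proof of Lemma \ref{local} we may restrict to the subspace where all $a_\gamma$ are translations by odd multiples of $1/(2k)$. After changing the coordinates along $\partial W$ by powers of $\sigma$, the data in $W$ then range over a space independent of $\lambda$, on which both functions $\ell_W$ are defined. Thus $\mathcal L$ is pulled back from a class in $H^1(\Sigma;\Z/2)$. This class is unique since the cover has odd degree. So it is $\MM$-invariant, and hence zero. \qed

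\medskip
For a nontrivial character $\chi$ of $H_1(\Sigma;\Z)$, the twisted cohomology of $\Sigma$ reduces to $V_\chi=H^1(\Sigma;\C_\chi)$, of dimension $2g-2$. Put $V_1=H^1(\Sigma;\C)$. Taking invariants of the symmetric group in the K\"unneth formula, as in \cite{Mac}, we get
\begin{equation}\label{Ck}
H^*(C_k;\C)=\bigoplus_{i+j\leq d_k}\Lambda^jV_1\ \oplus\bigoplus_{\chi^k=1,\ \chi\neq1}\Lambda^{d_k}V_\chi,
\end{equation}
with the summands in degrees $j+2i$ and $d_k$ respectively. This turns Theorem \ref{main} into Corollary \ref{poincare}.

We use Looijenga's theorem \cite{Lo} in the following form. Let $g\geq3$, and let $\chi$ have finite order. The Zariski closure of the image in ${\rm GL}(V_\chi)$ of the stabilizer of $\chi$ in $\MM$ has Lie algebra $\mathfrak{sp}(V_\chi)$ if $\chi^2=1$, and $\mathfrak{sl}(V_\chi)$ otherwise.

\medskip
{\sc Proof of Theorem \ref{B}.} Finite generation follows from Lemma \ref{exhaust} and Proposition \ref{thom}. The filtration $Z^k$ gives a spectral sequence with
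$$E_1=\textstyle\bigoplus_kH^{*-r_k}(C_k;\C),$$
converging to $H^*_{S^1}(\PP_e;\C)$. We must show that it degenerates. If $g=2$, the only possible term with $k>1$ lies in degree $0$, and no differential can reach it. Let $g\geq3$.

A subgroup $\MM'$ of finite index in $\MM$ fixes all the characters in (\ref{Ck}), and the fibres of the $C_k$ over the divisors $d_ko$. We may take it to act on $E_1$ through its actions on the $V_\chi$. Let $\mathfrak g$ be the Lie algebra of its Zariski closure in $\prod{\rm GL}(V_\chi)$. A nonzero differential would give an irreducible $\mathfrak g$-module occurring in $E_1$ in two consecutive degrees.

Let $\mathfrak g_\chi$ be the kernel of the action on $V_\chi$. As $\mathfrak g/\mathfrak g_\chi$ is simple, every nontrivial constituent of $\Lambda^*V_\chi$ has kernel $\mathfrak g_\chi$. We claim that $\mathfrak g_\chi\neq\mathfrak g_{\chi'}$ if $\chi\neq1$ and the orders $a,a'$ of $\chi,\chi'$ are coprime. The group ${\rm Sp}(2g,\Z)$ maps onto ${\rm Sp}(2g,\Z/a)\times{\rm Sp}(2g,\Z/a')$, and is transitive on characters of a given order. So there is a separating simple closed curve such that $\chi'$ is trivial on one side, while $\chi$ is nontrivial on both. The class of this curve in twisted homology vanishes for $\chi'$. It does not vanish for $\chi$, by the Mayer--Vietoris sequence. Hence the powers of its Dehn twist act trivially on $V_{\chi'}$ and by nontrivial transvections on $V_\chi$. This proves the claim.

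Since $r_k$ is even, a constituent in odd degree is of one of two kinds. The first lies in $\Lambda^jV_1$ with $j$ odd. It is nontrivial, so by the claim it does not occur in $\Lambda^*V_\chi$, $\chi\neq1$. Nor does it occur in $\Lambda^{j'}V_1$ with $j'$ even, because $-1\in{\rm Sp}(V_1)$. So it occurs in no even degree.

The second kind is $\Lambda^{d_k}V_\chi$, $\chi\neq1$, in the odd degree $kd_k$. Then $\chi$ has odd order and $0<d_k<2g-2$, so this module is irreducible and nontrivial. By the claim it can occur only in summands $\Lambda^{d_{k'}}V_{\chi'}$ with $\gcd(k,k')>1$. But then $kd_k-k'd_{k'}\neq\pm1$. Hence all differentials vanish. \qed

\section{Appendix A: The proof of Proposition \ref{harm}}

We use the harmonic normalization of \cite{DKN}, \cite{DKNP}. A probability measure $\nu$ is {\em stationary} for $\varphi$ if it is the average of its $4g$ images under the generators and their inverses. Then $\nu(aI)\leq4g\,\nu(I)$ for each of these maps $a$ and each interval $I$. So the set $\DD$ of tuples for which Lebesgue measure is stationary is compact.

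For $\varphi\in\Omega$ the stationary measure $\nu_\varphi$ is unique, has no atoms, and is supported on the unique minimal set \cite[Section 5]{DKN}. By uniqueness it is continuous in $\varphi$. Let $\eta_\varphi$ be its distribution function, normalized by $\int_0^1(\eta_\varphi(x)-x)\,dx=0$. It semiconjugates $\varphi$ to a minimal tuple $r(\varphi)\in\DD\cap\Omega$. The homotopy is the conjugation by $(1-t)\id+t\eta_\varphi$. It is continuous at $t=1$, because the graphs of the generators converge to graphs of homeomorphisms.

Semiconjugate points of $\DD\cap\RR_e$ are minimal, hence conjugate. The conjugacy preserves the stationary measure, so it is a rotation. Thus $\XX_e=(\DD\cap\RR_e)/S^1$. The stabilizers are finite, since there is no invariant measure. The Vietoris--Begle theorem gives the last statement. \qed

\section{Appendix B: The proof of Lemma \ref{arcs}}

This is Hatcher's surgery argument \cite{Ha}, applied to actual arcs. We contract a given finite subposet. Let $\mathcal F$ be the set of arcs occurring in it. Choose a graph $\Gamma_0$ made of arcs of $\mathcal A$, with a single vertex $s_0\in S$. Take it transverse to $\mathcal F$, with end directions different from those of $\mathcal F$.

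Suppose an arc of $\Gamma_0$ meets $\mathcal F$ in its interior. Let $z$ be the first such point from one end, and let $z\in\gamma\in\mathcal F$. Cut $\gamma$ at $z$, and lead the two halves to $s_0$ on either side of that initial segment. Push them slightly off $\gamma$ to get arcs $\gamma',\gamma''\in\mathcal A$. They bound a thin triangle with $\gamma$, and miss every arc of $\mathcal F$ disjoint from $\gamma$. For the graphs containing $\gamma$ we have inclusions of graphs
$$\Gamma\subset\Gamma\cup\{\gamma',\gamma''\}\supset(\Gamma\setminus\{\gamma\})\cup\{\gamma',\gamma''\}.$$
Leaving the other graphs fixed, we get a homotopy through monotone maps. It lowers the total number of intersections of the arcs of $\mathcal F$ with $\Gamma_0$. When none is left, the inclusions $\Gamma\subset\Gamma\cup\Gamma_0\supset\Gamma_0$ complete the contraction. \qed

\end{document}
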